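\documentclass[11pt,leqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\mc{\mathcal}
\def\Hom{\mathrm{Hom}}
\def\GL{\mathrm{GL}}
\def\rk{\operatorname{rk}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Plane curve singularities and mutation classes of quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A real morsification of a plane curve singularity gives rise to a quiver.
We prove the conjecture of Fomin, Pylyavskyy, Shustin, and Thurston that two such quivers are mutation equivalent if and only if the singularities have the same complex topological type.
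Both sides are compared with the moduli space of rank one objects on a Legendrian link: mutations come from smoothing double points, and Puiseux exponents are recovered by counting objects with skein relations.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We show that two pieces of data attached to a real plane curve singularity carry the same information.
\begin{enumerate}[1)]
\item The topological type of the complex singularity
\item The mutation class of the quiver of a real morsification
\end{enumerate}
The first is classical and does not see the real structure.
The second is read off from a picture in the real plane, which depends on the real form and on a choice of deformation.
That each determines the other is the main conjecture of Fomin--Pylyavskyy--Shustin--Thurston~\cite{fpst}.
They verify it for simple singularities and obtain partial results for \textit{malleable} divides, those which can be brought into a braid-like form by triangle moves.
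Casals~\cite{casals_skeleta} interprets morsifications as Lagrangian skeleta, and in~\cite{casals_monodromy} relates the mutation class to the monodromy of the singularity.
These are the closest earlier works.
Homological monodromy determines the type of an irreducible germ, but for reducible germs even the Seifert form does not~\cite{dbm}.
To our knowledge both implications of the conjecture were open.

\subsection{Two invariants of a real singularity}

\subsubsection*{The topological type}

Let $C=\{f=0\}$ be a reduced curve germ at the origin of $\CC^2$, with multiplicity $m$, Milnor number $\mu$, and branches $C_1,\ldots,C_r$.
Two germs have the same topological type if and only if their branches can be matched so that the characteristic Puiseux exponents and the intersection numbers $I_{ij}=C_i\cdot C_j$ agree, see~\cite{wall}.

\subsubsection*{The quiver}

Suppose $f$ is real. Its branches need not be.
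A \textit{real morsification} is a real analytic deformation $f_t$ such that, for small $t>0$, all $\mu$ critical points of $f_t$ near the origin are real and nondegenerate, and those on $C_t=\{f_t=0\}$ are exactly the saddles.
The real locus $D$ of $C_t$ in a Milnor disk is the \textit{divide}.
Its \textit{regions} are the components of the complement which do not meet the boundary of the disk.
Each is an open disk containing one extremum.

The quiver $Q(D)$ has a vertex $\bullet$ for each node and a vertex $\oplus$ or $\ominus$ for each region, according to the sign of $f_t$.
Each corner of a region gives an arrow between that region and the node, and each edge of $D$ separating two regions gives an arrow between them.
The arrows are oriented by the rule $\bullet\to\oplus\to\ominus\to\bullet$.
Mutating once at every node reverses all arrows, so $Q(D)$ is mutation equivalent to its opposite.

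\subsection{Main result}

\begin{theorem}\label{thm_main}
Let $D$ and $D'$ be the divides of real morsifications of real isolated plane curve singularities $C$ and $C'$.
Then $Q(D)$ and $Q(D')$ are mutation equivalent if and only if $C$ and $C'$ have the same complex topological type.
\end{theorem}

No assumption is made on the branches, the real forms, or the shape of the divides.
The two implications are Theorem~\ref{thm_forward} and Theorem~\ref{thm_backward} below.

Both pass through an affine variety $X_C$, the moduli space of framed rank one objects on a Legendrian link $\Lambda_C$.
It depends only on the topological type of $C$.

\begin{theorem}
For every real morsification of $C$, the ring $\mc O(X_C)$ is an upper cluster algebra with mutable quiver $Q(D)$ and $m-1$ invertible frozen variables.
\end{theorem}

See Theorem~\ref{thm_chart}.
That $X_C$ has a cluster structure coming from a positive braid word is due to Shen--Weng~\cite{shen_weng}.
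What we need is one for an arbitrary morsification.
For irreducible germs a single polynomial then suffices to tell mutation classes apart.

\begin{theorem}
If $C$ is irreducible, the polynomial $|X_C(\FF_q)|/(q-1)^{m-1}$ determines the characteristic exponents of $C$.
\end{theorem}

This is proved as Theorem~\ref{thm_branch}.

\subsection{Smoothing and counting}

The counting step draws on Haiden's comparison of Legendrian skein algebras with Hall algebras~\cite{haiden}.
There one considers all rank one objects on a Legendrian link at once.
Smoothing a double point picks out an open part of this moduli space, and as a result the count of objects obeys skein relations.
We use the count, in the skein of the annulus, to recover Puiseux exponents.
An analogous smoothing one dimension higher, for the nodes of a complex curve which bounds the link, produces mutations.
The dictionary is as follows, where a curve is \textit{exact} if $\Im(y\,dx)$ has a primitive on it.

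\begin{center}
\begin{tabular}{c|c}
Curves & Moduli \\
\hline
topological type of $C$ & the variety $X_C$ with its torus action\\
smooth exact curve near $C$ & cluster chart \\
two smoothings of a node & mutation \\
partition of the branches & locus of direct sums \\
exponents of a branch & number of $\FF_q$-points
\end{tabular}
\end{center}

The main new geometric fact is that any two morsifications of the same topological type are joined by a family of exact curves with only nodes.

Several other ideas are borrowed.
The relation between point counts and link polynomials goes back to \cite{henry_rutherford,stz}, and Galashin--Lam~\cite{galashin_lam} use such counts as invariants of quivers.
The passage from Lagrangian surfaces to cluster charts is that of \cite{stwz,stw,casals_weng}; what we quote from this theory is collected in Theorem~\ref{thm_fillings}.
Exact curves are a local version of Boutroux curves~\cite{bertola}.
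Our uniqueness argument for them is modeled on the one for harmonic maps to buildings, cf.~\cite{gromov_schoen,knps}.

\subsection{Further directions}

The sequence of mutations we obtain comes from a generic path in a function space.
We have no bound on its length, and we do not know whether it can be realized by local moves of plabic graphs.
Nor does the proof decide whether every divide of a morsification is malleable.

\subsection{Outline}

Section~\ref{sec_cluster} has the facts about cluster varieties which are used later.
Section~\ref{sec_links} defines $\Lambda_C$ and $X_C$ and recalls how fillings give charts.
In Section~\ref{sec_exact} we study exact curves and prove that the topological type determines the mutation class.
Section~\ref{sec_recover} proves the converse.

\section{Cluster varieties}
\label{sec_cluster}

After fixing definitions we show in Subsection~\ref{subsec_recognize} that a seed, and its mutations, can be recognized from the divisors outside its torus.
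Subsection~\ref{subsec_stack} attaches a stack to a mutation class.
Varieties are over $\CC$.

\subsection{Definitions}

Let $Q$ be a quiver without loops or $2$-cycles, with $|Q|$ vertices.
A \textbf{seed} of type $Q$ is a lattice $N$ with vectors $e_v\in N$ and $\varphi_v\in N^*$, indexed by the vertices, such that each of the two families is part of a basis and
\[
\varphi_v(e_w)=\#\{v\to w\}-\#\{w\to v\}.
\]
Let $T$ be the torus with characters $z^a$, $a\in N$.
Given a primitive $e\in N$, a $\varphi\in N^*$ with $\varphi(e)=0$, and $s\in\CC^\times$, let $T(e,\varphi,s)$ be the torus birational to $T$ whose characters are
\[
z^a(1+sz^e)^{-\varphi(a)},\qquad a\in N.
\]
Put $T_v:=T(e_v,\varphi_v,1)$ and
\[
U:=\mc O(T)\cap\bigcap_v\mc O(T_v).
\]
In a basis of $N$ dual to one containing the $\varphi_v$, the $e_v$ are the columns of an extended exchange matrix of full rank, and the $T_v$ are the adjacent cluster tori.
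By \cite[Corollary 1.9]{bfz}, $U$ is the upper cluster algebra with frozen variables inverted.
In particular it is unchanged by mutation at $v$, which produces a seed on $T_v$ whose type is the mutated quiver.

Replacing all $e_v$ by $-e_v$ reverses $Q$ and changes none of the tori.
Also, if tori $T(e_v,\varphi_v,s_v)$ are given, we can make all $s_v=1$ by moving the origin of $T$.

\subsection{Recognizing seeds}
\label{subsec_recognize}

Let $X$ be a smooth affine variety with $\mc O(X)$ factorial.
An open torus $T\subset X$ is a \textbf{chart of type $Q$} if, for some choice of origin, it has a seed of type $Q$ with $U=\mc O(X)$.
Then each $T_v$ is a chart of the mutated type.

\begin{lemma}\label{lem_divisors}
Let $T\subset X$ be an open torus with a seed of type $Q$.
Then $U=\mc O(X)$ if and only if all $T_v$ are open subsets of $X$ and $\rk\mc O(X)^\times/\CC^\times\geq\rk N-|Q|$.
In this case the components of $X\setminus T$ are the closures $E_v$ of the divisors $\{1+z^{e_v}=0\}\subset T_v$.
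\end{lemma}

\begin{proof}
The conditions are necessary, since $T_v$ is obtained by inverting cluster variables and $z^a$ is a unit of $U$ when all $\varphi_v(a)$ vanish.
Suppose they hold.
The complement of $T$ has pure codimension one.
By factoriality its number of components is $\rk N-\rk\mc O(X)^\times/\CC^\times\leq|Q|$.
The function $z^a$ has order $\varphi_v(a)$ along $E_v$, so the $E_v$ are distinct and lie outside $T$.
Thus they are all the components.
Hence $T$ and the $T_v$ cover $X$ up to codimension two, and $\mc O(X)=U$.
\end{proof}

\begin{lemma}\label{lem_rigid}
Let $T\subset X$ be a chart of type $Q$.
\begin{enumerate}[1)]
\item If $T(e,\varphi,s)$ with $\varphi\neq0$ is an open subset of $X$, then it is one of the $T_v$.
\item If $Q$ is connected and $T$ is also a chart of type $Q'$, then $Q'$ is isomorphic to $Q$ or its opposite.
\end{enumerate}
\end{lemma}

\begin{proof}
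The divisor $E_v$ determines $\varphi_v$ as the order of vanishing of characters.
It determines $\ZZ e_v$ as the set of $a\in\ker\varphi_v$ for which $z^a$ is constant on $E_v$.

In 1), the divisor $\{1+sz^e=0\}$ of $T(e,\varphi,s)$ lies outside $T$, so its closure is some $E_v$.
Therefore $\varphi=\varphi_v$, $e=\pm e_v$, and $1+sz^e$ is a monomial multiple of $1+z^{e_v}$.
The two tori thus have the same ring of functions.

In 2), the divisors identify the vertex sets so that $\varphi'_v=\varphi_v$ and $e'_v=\pm e_v$.
Both matrices $\varphi_v(e_w)$ and $\varphi'_v(e'_w)$ are skew-symmetric, so adjacent vertices have the same sign.
\end{proof}

\subsection{The stack of a quiver}
\label{subsec_stack}

Let $N_0\subset N$ be the span of the $e_v$.
The torus $H:=\Hom(N/N_0,\CC^\times)$ acts on $U$, and we put
\[
\mathfrak M(Q):=[\operatorname{Spec}U/H].
\]

\begin{lemma}\label{lem_stack}
Up to isomorphism, $\mathfrak M(Q)$ depends only on the mutation class of $Q$.
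\end{lemma}

\begin{proof}
The argument is the usual change of frozen variables, cf.~\cite{lam_speyer}.
Mutation preserves $U$ and the action of $H$, so we only have to compare seeds of the same type.
Adding to $N$ a summand on which all $\varphi_v$ vanish multiplies $\operatorname{Spec}U$ and $H$ by the same torus, and leaves the stack unchanged.
Write $N=N_0\oplus N_1$ and add such a summand $\ZZ^{|Q|}$.
The map $(\varphi_v):N\to\ZZ^{|Q|}$ is onto, so after adding elements of $N$ to the basis of the new summand, $(\varphi_v)$ is the identity on it.
Subtracting elements of this summand from a basis of $N_1$, we make $(\varphi_v)$ vanish on $N_1$, which can then be dropped.
What remains depends only on $Q$.
\end{proof}

Suppose $X$ has a chart of type $Q$, with $Q$ connected.
The $H$-invariant units on $X$ are, up to constants, the $z^a$ with $a$ in
\[
K:=N_0\cap\bigcap_v\ker\varphi_v .
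\]
They define a map $X\to\Hom(K,\CC^\times)$ with fibers $X_c$.
If $H$ acts freely on $X_c$ for general $c$, we call $Y_c:=X_c/H$ a \textbf{general leaf}.
It is a smooth irreducible affine variety of dimension $|Q|-\rk K$.
By Lemma~\ref{lem_divisors} it is covered up to codimension two by the tori coming from $T$ and the $T_v$, which have character lattice $N_0/K$.

\begin{lemma}\label{lem_product}
If two finite products of general leaves are isomorphic as varieties, then their factors of positive dimension agree up to order and isomorphism.
\end{lemma}

\begin{proof}
Call a regular form on a smooth variety \textit{logarithmic} if it has logarithmic poles on a normal crossing compactification.
This is independent of the compactification and can be tested on a dense open subset.
Such forms satisfy the K\"unneth formula, and on a torus they are the invariant forms.

Let $Y$ be a general leaf of positive dimension and $W=(N_0/K)\otimes\CC$.
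The $e_v$ are nonzero in $W$ and span it, and $\langle e_v,e_w\rangle:=\varphi_v(e_w)$ is a symplectic form on $W$.
On passing to the torus of $T_v$, the form $d\log z^a$ acquires the polar part $\varphi_v(a)\,d\log(1+z^{e_v})$.
Hence $Y$ has no nonzero logarithmic $1$-forms, and its logarithmic $2$-forms are the $\eta\in\bigwedge^2W$ with
\[
\iota_{\varphi_v}\eta=c_ve_v\quad\text{for all $v$ and some $c_v\in\CC$}.
\]
Antisymmetry of $\eta$ gives $c_v=c_w$ for adjacent vertices, so all $c_v$ are equal.
The logarithmic $2$-forms are therefore the multiples of a single form $\eta_Y$, which is generically nondegenerate.

On $Y_1\times\cdots\times Y_k$ the logarithmic $2$-forms have the basis $\eta_{Y_i}$.
Among the nonzero ones, the multiples of basis elements are those whose generic kernel is maximal under inclusion.
An isomorphism of products thus permutes these lines, and so permutes the distributions $TY_i$, which generically equal $\bigcap_{j\neq i}\ker\eta_{Y_j}$.
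Their maximal integral manifolds are the copies of the factors.
\end{proof}

\section{Legendrian links and fillings}
\label{sec_links}

The material of this section is known, and we put it in the form in which it will be used.
Subsection~\ref{subsec_setup} describes rank one objects on a Legendrian braid, Subsection~\ref{subsec_link} defines the link of a singularity, and Subsection~\ref{subsec_fillings} states what we need about fillings.

\subsection{Setup and conventions}
\label{subsec_setup}

Let $\Gamma\to S^1$ be a covering with $m$ sheets and $h$ a real function on $\Gamma$ whose local branches $h_1,\ldots,h_m$ have pairwise distinct $1$-jets.
These jets form a Legendrian link $\Lambda\subset J^1S^1$.
The crossings of the graphs of the $h_j$ define a positive braid $B$.

A basis $b_1,\ldots,b_m$ of a vector space $V$ with real weights $h_1,\ldots,h_m$ defines a filtration, which we record as the function
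\[
\ell\Big(\sum c_jb_j\Big)=\max\{h_j\mid c_j\neq0\}.
\]
A family of filtrations is \textbf{locally split} with weights $h_j$ if it is given in this way, locally in the parameter, by a constant basis.
A \textbf{rank one object} on $\Lambda$ is an $m$-dimensional space $V$ with a locally split family $\ell_\theta$, $\theta\in S^1$, with weights $h_j(\theta)$.
Equivalently, it is a closed chain of complete flags in $V$ whose relative positions are the letters of $B$.
These are the sheaves of microlocal rank one of \cite{stz,stwz} whose underlying local system on $S^1$ is constant.
For an isotopy of such links, every object extends uniquely to a locally split family over $S^1\times[0,1]$, and this identifies the moduli stacks~\cite{gks,stz}.

The graded pieces of an object form a rank one local system $\mathrm{gr}$ on $\Gamma$.
Let $P\subset\Gamma$ be the fiber over a base point, and let $X(\Lambda)$ parametrize objects with a trivialization of $\mathrm{gr}$ over $P$.
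The torus $H=(\CC^\times)^P/\CC^\times$ acts by changing the trivialization.

\subsection{The link of a singularity}
\label{subsec_link}

Put $\alpha:=\Im(y\,dx)$ and $\omega:=-d\alpha$.
This identifies $\CC^2$ with the cotangent bundle of the $x$-plane.
Complex curves are Lagrangian, and $\alpha$ vanishes on $\RR^2$.
Write $x=\rho e^{i\theta}$.
A multivalued function with branches $h_j(x)$ is \textbf{expanding} on a circle $|x|=\rho$ if each difference $h=h_i-h_j$, $i\neq j$, satisfies there
\begin{equation}\label{eq_expanding}
\partial_\theta h=0\quad\Longrightarrow\quad h\,\partial_\rho h>0 .
\end{equation}
This is a $C^1$-open condition, and it implies that the restriction to the circle defines a link as above.

Given a germ $C$, choose linear coordinates, real if $C$ is, such that $x=0$ is not tangent to $C$.
Let $y_1(x),\ldots,y_m(x)$ be the Puiseux roots and
\[
F_j:=\int_0^xy_j\,dx,\qquad h_j:=\Im F_j .
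\]
For $F=F_i-F_j$ the ratio $xF'/F$ tends to $1+\operatorname{ord}(y_i-y_j)\geq2$ as $x\to0$.
Since $\partial_\theta h=\Re(xF')$ and $\rho\partial_\rho h=\Im(xF')$, there is an $R$ such that the $h_j$ are expanding on all circles $0<\rho\leq R$.
We call the representative of $C$ over such a disk a \textbf{central curve}.
Let $\Lambda_C$ be the link on $|x|=R$ and $X_C:=X(\Lambda_C)$.

\begin{lemma}\label{lem_link}
$X_C$ is an affine open subset of an affine space.
Two germs of the same topological type are joined, for small $R$, by a path of central curves.
In particular $X_C$, with its $H$-action, depends only on the topological type.
\end{lemma}

\begin{proof}
For small $R$ all differences $F_i-F_j$ rotate counterclockwise as $\theta$ increases, so $B$ is the braid traced by the points $F_j$.
The same holds for the points $F_j/x$, which trace a positive braid $B_0$.
Thus $B=B_0\Delta^2$, where $\Delta$ is the half twist.
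An object is then a chain of flags of type $B_0$ together with one flag transverse to both of its ends.
That flag, the first flag of the chain, and the trivialization determine a basis of $V$.
Chains of type $B_0$ with given first flag form an affine space, and the remaining transversality condition is the nonvanishing of some minors.

If two germs have the same type, there is a monodromy equivariant bijection between their roots which preserves the numbers $\nu_{ij}=\operatorname{ord}(y_i-y_j)$, see \cite[Chapter 4]{wall}.
The roots $(1-\tau)y_j+\tau y'_j$ have these same contact orders for all but finitely many $\tau\in\CC$.
Take a path from $0$ to $1$ avoiding those values.
By compactness one radius $R$ serves along the whole path.
\end{proof}

From now on all links are isotopic to some $\Lambda_C$, so the results of Section~\ref{sec_cluster} apply to $X(\Lambda)$.

\subsection{Fillings}
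\label{subsec_fillings}

A \textbf{filling} of $\Lambda$ is a connected oriented embedded Lagrangian surface $L\subset\CC^2$, proper over the $x$-plane, with the following properties.
The form $\alpha|_L$ has a primitive, and for large $\rho$ the surface consists of $m$ sheets on which the primitive is $\rho\,h_j(\theta)$.
Moreover $L$ has a grading in which all these sheets have the same degree.

A \textbf{compressing disk} is an embedded Lagrangian disk which meets $L$ exactly and cleanly along its boundary $\gamma$.
Let $\nu$ be the inward normal of the disk and let $n\in TL$ satisfy $\omega(n,\nu)>0$.
We orient $\gamma$ so that $(\dot\gamma,n)$ is a positive basis of $TL$.
Surgery along the disk gives another filling; its local model is recalled in Subsection~\ref{subsec_smoothing}.

\begin{theorem}[\cite{jin_treumann,stwz,stw}]\label{thm_fillings}
Let $L$ be a filling of $\Lambda$.
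\begin{enumerate}[1)]
\item
There is an $H$-equivariant open embedding of $T(L):=\Hom(H_1(L,P),\CC^\times)$ into $X(\Lambda)$.
On $T(L)$, parallel transport of $\mathrm{gr}$ along an arc of $\Gamma$ with ends in $P$ is, up to sign, the character defined by that arc.
An isotopy through fillings, in which $\Lambda$ may move, induces an isomorphism of the pairs $(X(\Lambda),T(L))$.
\item
Let $L'$ be obtained by surgery along a compressing disk whose boundary $\gamma$ is nonzero in $H_1(L)$.
Then $T(L')=T(\gamma,\epsilon\langle\gamma,\cdot\rangle,\pm1)$, where $\langle\cdot,\cdot\rangle$ is the intersection pairing and the sign $\epsilon$ depends only on conventions.
\item
Suppose that over $|x|\leq R$ the filling is a complex curve with expanding primitive, and that it is extended outward as described below.
Then each object in $T(L)$ extends, over this disk minus a finite set, to a locally split family whose weights are the values of the primitive.
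\end{enumerate}
\end{theorem}

Parts 1) and 3) express sheaf quantization~\cite{guillermou,jin_treumann}: local systems on $L$ embed fully faithfully in sheaves on $\CC\times\RR$ with singular support on the Legendrian lift of $L$.
Over a branched cover such a sheaf is a family of flags, as in~\cite{casals_zaslow}.
Part 2) is the surgery formula of \cite{stw}, which is used in this form in \cite{casals_weng,casals_gao}.
Some of these sources take fillings which are conical in the cotangent fibers.
Ours are of that kind for the projection to the $y$-plane, and the Fourier--Sato--Tamarkin transform~\cite{tamarkin} passes between the two descriptions.

\subsubsection{Extending to infinity}

Suppose a compact exact Lagrangian over $|x|\leq R$ consists near its boundary of $m$ sheets with expanding primitive $h_j$.
Replace $h_j$ there by
\[
k(\rho)\,h_j(\varrho(\rho),\theta).
\]
Here $k$ and $\varrho$ are nondecreasing with $k'+\varrho'>0$; initially $k=1$ and $\varrho=\rho$, and eventually $k$ is proportional to $\rho$ and $\varrho$ is a constant slightly less than $R$.
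By \eqref{eq_expanding} the new sheets have distinct differentials, so the extension is embedded.

For a smooth connected complex curve the result is graded as required.
Indeed, the complex lines form a simply connected subset of the Lagrangian Grassmannian, and those transverse to the $y$-axis form a connected subset of it.
So we obtain a filling, and we will make this extension without further comment.

\section{Exact curves}
\label{sec_exact}

Here we prove that the topological type determines the mutation class.
Subsection~\ref{subsec_space} shows that exact nodal curves are locally parametrized by the boundary values of their primitive.
In Subsection~\ref{subsec_smoothing} we smooth their nodes, and in Subsection~\ref{subsec_mors} we apply this to morsifications.
Subsection~\ref{subsec_connected} joins two morsifications by exact nodal curves.

\subsection{The space of curves}
\label{subsec_space}

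Let $\mc A$ be the algebra of holomorphic functions on $|x|<R$ with boundary values in the Sobolev space $W^{3,2}$.
Consider connected curves
\[
f=y^m+a_1y^{m-1}+\cdots+a_m=0,\qquad a_k\in\mc A,
\]
with distinct roots over $|x|=R$, together with an identification of the boundary with a fixed covering $\Gamma$.
They form a separable Hilbert manifold $\mc D$.
A tangent vector $\dot f$ at $C$ gives the form $\dot y\,dx=-\dot f\,dx/f_y$.
This identifies the tangent space with the sections of the dualizing sheaf of $C$ which have $W^{3,2}$ boundary values.

We write $\Sigma$ for the normalization of $C$.
Every component of $\Sigma$ has boundary.
So there are meromorphic forms on $\Sigma$ with arbitrarily prescribed periods, principal parts, and finite jets at finitely many points.
The map
\[
\kappa:\mc D\longrightarrow W^{3,2}(\Gamma)\,d\theta,\qquad C\longmapsto\alpha|_\Gamma
\]
is smooth, and it is Fredholm.
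Indeed, up to finite-dimensional spaces its differential is $du\mapsto du|_\Gamma$ on harmonic functions $u$ on $\Sigma$, and the Dirichlet problem is uniquely solvable.

Call $C$ \textbf{exact} if $\alpha$ has a primitive which is continuous on $C$, including at the singular points.
Its boundary value is an element
\[
h(C)\in\mc B:=W^{4,2}(\Gamma)/\RR .
\]
Central curves are exact.
We call $C$ \textbf{nodal} if all its singularities, possibly none, are ordinary double points.

\begin{lemma}\label{lem_closed}
The exact curves form a closed subset of $\mc D$.
On this subset the primitive, normalized at one point of $\Gamma$, varies continuously, and so does $h(C)$.
\end{lemma}

\begin{proof}
Consider a connected curve of degree at most $m$ over a disk of radius $\varepsilon$, with at most $k$ critical values.
The preimage of the segments from the center to the critical values is a connected graph.
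So any two points of the curve are joined by a path whose projection has length at most $(mk+2)\varepsilon$.

Let exact curves $C_n$ converge to $C$.
By this estimate their primitives are uniformly bounded.
A subsequence therefore converges to a primitive on $C$ away from the critical values of $C$.
Near any point of $C$ over a critical value, the part of $C_n$ over an $\varepsilon$-disk is a small deformation of a reduced plane curve germ, hence connected for large $n$.
The primitive varies by $O(\varepsilon)$ on it.
Thus the limit is continuous on $C$.
It is unique because $C$ is connected, so the whole sequence converges.
Convergence in $\mc B$ follows from $dh(C)=\kappa(C)$.
\end{proof}

We will need the first variation of the primitive.
Let $\iota_s:\Sigma\to\CC^2$ be a smooth family of normalizations of an equisingular family of curves.
Choose it so that the preimages of the singular points are fixed and $x\circ\iota_s$ is fixed near $\Gamma$.
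Let $\xi$ be the velocity and $h_s$ a primitive of $\iota_s^*\alpha$.
By Cartan's formula,
\begin{equation}\label{eq_variation}
u:=\dot h-\alpha(\xi)\quad\text{satisfies}\quad du=\iota^*(\iota_\xi d\alpha)=\Im(\dot y\,dx),\qquad u|_\Gamma=\dot h|_\Gamma .
\end{equation}
So $u$ is the harmonic extension to $\Sigma$ of the variation of the boundary values.

\begin{lemma}\label{lem_local}
Near an exact nodal curve $C$, the map $h$ is a homeomorphism from the set of exact curves onto an open subset of $\mc B$.
Smooth exact curves are dense near $C$.
\end{lemma}

\begin{proof}
Let $p_1,\ldots,p_k$ be the nodes.
We use the volume preserving Morse lemma~\cite{vey}, with parameters.
It gives holomorphic coordinates $x_l,y_l$ near $p_l$, depending smoothly on a nearby curve $\widetilde C$, such that $dx_l\wedge dy_l=dx\wedge dy$ and
\begin{equation}\label{eq_neck}
\widetilde C=\{x_ly_l=i\varepsilon_l\}.
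\end{equation}
The period of $\alpha$ around this neck vanishes if and only if $\varepsilon_l$ is real.

Consider the pairs consisting of $\widetilde C$ and a primitive of $\alpha$ on the complement of the necks.
Such a primitive exists when the $\Im\varepsilon_l$ and the periods over $H_1(\Sigma)$ vanish.
These functions have independent differentials, so the pairs form a manifold.
Its tangent space at $C$ consists of the harmonic functions on $\Sigma$ with singularities $\pm\dot\varepsilon_l\log|\cdot|$ at the two preimages of each $p_l$.
Such a function is determined by its boundary values and the $\dot\varepsilon_l$, and these are arbitrary.
Hence $(h,\varepsilon)\in W^{4,2}(\Gamma)\times\RR^k$ are local coordinates.

Integrating $\alpha$ through the necks, we find that the primitive extends over $\widetilde C$ if and only if
\[
\varepsilon_l\log|\varepsilon_l|+\phi_l(h,\varepsilon)=0,\qquad l=1,\ldots,k,
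\]
with $\phi_l$ smooth.
The function $\sigma=\varepsilon\log|\varepsilon|$ has a $C^1$ inverse near $0$, with derivative $0$ at $0$.
By the implicit function theorem the equations have a unique small solution $\sigma(h)$, of class $C^1$.
This proves the first claim.

By \eqref{eq_variation}, the differential of $\sigma_l$ at $C$ is, up to sign, the difference of the values of $u$ at the two preimages of $p_l$.
These functionals are independent, so $\sigma$ is a submersion.
Thus the curves with all $\varepsilon_l\neq0$ are dense, and every choice of signs of the $\varepsilon_l$ occurs.
\end{proof}

\subsection{Smoothing nodes}
\label{subsec_smoothing}

We work in coordinates \eqref{eq_neck} at a node $xy=0$.
The hypersurface $\Re(xy)=0$, minus the origin, has coordinates $(w,p)\in\RR^2\setminus0$ and $\vartheta\in S^1$ given by
\begin{equation}\label{eq_model}
x=e^{i\vartheta}\Big(\frac{\lambda+w}2+ip\Big),\qquad
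y=e^{-i\vartheta}\Big(\frac{\lambda-w}2+ip\Big),\qquad
\lambda=\sqrt{w^2+4p^2}.
\end{equation}
One computes
\[
xy=i\lambda p,\qquad |x|^2+|y|^2=\lambda^2,\qquad \Im(y\,dx)=p\,dw+d\Big(\frac{(\lambda-w)p}{2}\Big).
\]
Hence the graph of any function $p(w)$ with $p(0)\neq0$ sweeps out an embedded Lagrangian annulus.
Where $p=0$ it agrees with the $x$-axis for $w>0$ and with the $y$-axis for $w<0$.
The orientation $dw\wedge d\vartheta$ is the complex one at both ends.

A \textbf{smoothing} of an exact nodal curve $C$ replaces each node by the annulus $p=g'(w)$, where $g$ is a small function with small compact support and $g'(0)\neq0$.
It is exact, with the same primitive as $C$ away from the nodes.
The \textbf{sign} at the node is that of $g'(0)$.
The points with $w=0$ and $p$ between $0$ and $g'(0)$ form a compressing disk in the plane $y=i\bar x$.
Surgery along it is the replacement of $g$ by $-g$.
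Its boundary is nonzero in homology, since it meets once an arc which runs from $\Gamma$ through the neck back to $\Gamma$.

\begin{lemma}\label{lem_smoothing}
Let $C$ be an exact nodal curve with expanding primitive.
Its smoothings are fillings, and depend up to isotopy only on the signs.
Every smooth exact curve sufficiently close to $C$ is isotopic through fillings to a smoothing of $C$.
\end{lemma}

\begin{proof}
We may shrink the disk slightly, so that closeness means $C^\infty$-closeness away from the nodes.
Remove small neighborhoods of the nodes from $C$, and choose a Weinstein neighborhood of the rest.
We can arrange that near the nodes the annulus of $p(w)$ is the graph of $p(w)\,dw$.
Let $S$ be the surface obtained by gluing in the cylinders with coordinates $(w,\vartheta)$.

Consider small closed $1$-forms $\eta$ on $S$ which on the cylinders equal $p_l(w)\,dw$ with $p_l(0)\neq0$.
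Each gives an embedded Lagrangian, on which $\alpha$ is cohomologous to $\eta$.
The small exact $\eta$ with given signs of the $p_l(0)$ form a convex set.
So their Lagrangians are isotopic through exact ones, and the primitives remain expanding.
This set contains the smoothings with these signs.

Now let $\widetilde C$ be a nearby smooth exact curve.
A small Hamiltonian isotopy matches its coordinates \eqref{eq_neck} with those of $C$.
It then also belongs to one of these sets, with $p_l$ defined by $\lambda p_l=\varepsilon_l$.
All signs occur by the proof of Lemma~\ref{lem_local}, so every smoothing inherits a grading from such a curve.
\end{proof}

\subsection{Morsifications}
\label{subsec_mors}

Let $C_t$ be a real morsification of $C$.
By Weierstrass preparation $C_t\to C$ in $\mc D$, and for small $t$ all regions lie over a small part of the disk.
We use the following results of A'Campo and Gusein-Zade~\cite{acampo,gusein_zade}, see also~\cite{agv}.
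The boundaries of the regions form a basis of $H_1(C_t)$.
The graph underlying $Q(D)$ is a Dynkin diagram of $C$, and so is connected.
Every topological type has a real representative with a real morsification.

Since $\alpha$ vanishes on $\RR^2$, the first fact shows that $C_t$ is exact.
Its primitive is expanding for small $t$ by Lemma~\ref{lem_closed}.
At each node choose the coordinates \eqref{eq_neck} real and such that $f_t>0$ where $xy>0$; this is possible by the substitution $(x,y)\mapsto(y,-x)$.
Let $L(D)$ be the smoothing with all signs positive.
It is diffeomorphic to the Milnor fiber.

\begin{theorem}\label{thm_chart}
$T(L(D))\subset X_C$ is a chart of type $Q(D)$, and $\mathfrak M(Q(D))\cong[X_C/H]$.
\end{theorem}

\begin{lemma}\label{lem_disks}
For each vertex $v$ of $Q(D)$ there is a compressing disk for $L(D)$.
Their boundaries $\gamma_v$ form a basis of $H_1(L(D))$, and the matrix $\langle\gamma_v,\gamma_w\rangle$ is that of the opposite of $Q(D)$.
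\end{lemma}

Different disks are allowed to intersect.

\begin{proof}
The disks of the nodes were given above.
Along an edge of $D$, a region meets $C_t$ cleanly, so we only have to modify regions near their corners.

Consider the corner $x,y>0$, and write $x=x_1+ix_2$, $y=y_1+iy_2$.
Let $\gamma$ be the curve $\vartheta=0$ in the annulus $p=g'(w)$.
The half-plane
\[
\{\gamma(w)+(s,s)\mid s\geq0\}
\]
is part of the Lagrangian graph $y_2=\partial G/\partial x_1$, $x_2=-\partial G/\partial y_1$ of the function $G=g(x_1-y_1)$.
On it $\Re(xy)=s\lambda+s^2$, so it meets the annulus exactly and cleanly along $\gamma$.
It agrees with the real quadrant where $x_1-y_1$ is outside the support of $g$.
Multiply $G$ by a cutoff function of $x_1+y_1$, at a distance from the node much larger than the size of $g$ and of its support.
There $\Re(xy)>0$, so no new intersections arise, and the surface joins the real region.
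The other three corners are treated by the symmetries $(x,y)\mapsto(-x,-y)$ and $(x,y)\mapsto(\bar x,-\bar y)$, which preserve $\omega$, the annulus, and $\RR^2$.
Opposite corners give disjoint pieces, so every region yields an embedded disk.

Collapsing the cycles of the nodes maps $L(D)$ to $C_t$, and takes the cycles of the regions to a basis of $H_1(C_t)$.
So the $\mu$ cycles $\gamma_v$ generate $H_1(L(D))\cong\ZZ^\mu$.

It remains to find the intersection numbers.
For a region $y_1>0$ bounded by $y=0$ we have $\nu=\partial_{y_1}$ and $n=\partial_{x_2}$.
Thus the boundary of every region is oriented counterclockwise.
For the disk of a node, $\omega=dw\wedge dp$, $\nu=-\partial_p$, and $n=-\partial_w$.
Thus $\gamma_\bullet$ is the circle $w=0$ with $\vartheta$ increasing.

In the annulus, the two $\oplus$-corners give the curves $\vartheta=0$ and $\vartheta=\pi$, with $w$ increasing.
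The two $\ominus$-corners give $\vartheta=-A(w)$ and $\vartheta=\pi-A(w)$, with $w$ decreasing.
Here $A=\arg(w+2ig'(w))$ goes from $0$ to $\pi$ as $w$ decreases, and up to homotopy we may take it monotone.
Each corner therefore contributes $1$ to $\langle\gamma_\oplus,\gamma_\bullet\rangle$ or to $\langle\gamma_\bullet,\gamma_\ominus\rangle$.
Along a common edge, $\gamma_\ominus$ joins $\gamma_\oplus$ from the left of $\gamma_\oplus$ and leaves to its right.
This contributes $1$ to $\langle\gamma_\ominus,\gamma_\oplus\rangle$.
There are no other intersections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_chart}]
Put $L=L(D)$, $N=H_1(L,P)$, $e_v=\gamma_v$, and $\varphi_v=\epsilon\langle\gamma_v,\cdot\rangle$.
The rank of $N$ is $\mu+m-1$.
Since $P$ meets every boundary component, $H_1(L)$ is a direct summand both of $N$ and of $N^*\cong H_1(L,\Gamma\setminus P)$.
So this is a seed, of type $Q(D)$ or its opposite.

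By Theorem~\ref{thm_fillings}, after moving the origin, the tori $T_v$ are the open subsets of $X_C$ given by the surgeries of $L$.
Transport along the $m$ arcs of $\Gamma\setminus P$ gives units on $X_C$.
The classes of these arcs span a sublattice of $N$ of rank $m-1$.
Now Lemma~\ref{lem_divisors} applies.
Finally $N/N_0=\widetilde H_0(P)$, so the two tori called $H$ agree.
\end{proof}

\subsection{Connectedness}
\label{subsec_connected}

We wish to prove the following.

\begin{theorem}\label{thm_forward}
If $C$ and $C'$ have the same topological type, then $Q(D)$ and $Q(D')$ are mutation equivalent.
\end{theorem}

The proof rests on two facts: an exact curve is determined by its boundary values, and singularities other than nodes occur in real codimension at least two.

\begin{lemma}\label{lem_unique}
Let $C,C'\in\mc D$ be exact curves with expanding primitives, each of which is central or a limit of smooth exact curves.
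If $h(C)=h(C')$, then $C=C'$.
\end{lemma}

\begin{proof}
Assume first that each curve is central or smooth.
Instead of equality, assume that the boundary values are so close that linear interpolation is an isotopy of links, and let $c=\sup_\Gamma|h-h'|$.
The isotopy identifies the two moduli spaces.

For a central curve every object extends over the punctured disk, since the links on the circles $0<\rho\leq R$ form an isotopy.
For a smooth curve the objects in a dense open set extend, by Theorem~\ref{thm_fillings}.
As the moduli space is irreducible, some object extends for both curves.
We get two locally split families $\ell_x,\ell'_x$ on one space $V$, defined off a finite set.
Put
\[
\delta(x):=\max_{b\in V\setminus0}\big(\ell_x(b)-\ell'_x(b)\big).
\]
In terms of local splitting bases, $\delta$ is the maximum of $h_i-h'_j$ over the pairs for which $b_i$ occurs in the expansion of $b'_j$.
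Thus $\delta$ is subharmonic.
It is bounded, so the finite set is removable.
On the boundary circle $\delta\leq c$, because the family over the isotopy is locally split and its weights move with speed at most $c$.
Hence $\delta\leq c$ everywhere, and likewise with the curves exchanged.
It follows that for every $k$ the $k$-th smallest values of the two primitives over $x$ differ by at most $c$.

In the situation of the lemma, apply this to approximating curves and pass to the limit using Lemma~\ref{lem_closed}.
The two primitives then have the same values over every $x$, so their differentials define the same curve.
The identifications of the boundary with $\Gamma$ agree because the branches of $h$ have distinct $1$-jets.
\end{proof}

\begin{lemma}\label{lem_codim}
The boundary values of exact curves which are not nodal lie in a countable union of submanifolds of $\mc B$ of finite codimension at least two.
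\end{lemma}

\begin{proof}
Near any curve, $\mc D$ maps submersively to the product of the versal deformation spaces of its singular points, because its tangent space surjects onto the sum of their Tjurina algebras.
Stratify these spaces into smooth equisingular strata with simultaneous normalization, see~\cite{gls}, and pull back.
This covers $\mc D$ by countably many submanifolds $\mc S$ of finite codimension.
The tangent space of $\mc S$ contains all forms vanishing to high order at the singular points, and these have arbitrary periods on $H_1(C)$.
So the exact curves form a submanifold of $\mc S$ of finite codimension, on which $h$ is a Fredholm map.

By \eqref{eq_variation} the differential of this map is injective.
Moreover the function $u$ of a tangent vector is constrained over each singular point.
It takes the same value at all preimages, and its differentials there are pullbacks of a single covector of $\CC^2$.
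For a singular point which is not a node, one of the following cases occurs.
\begin{itemize}
\item There is a singular branch. Then $du$ vanishes at the corresponding point of $\Sigma$.
\item There are at least three branches. Then $u$ has equal values at three points.
\item There are two smooth tangent branches. Then $du$ agrees at two points, under the identification of the tangent lines.
\end{itemize}
Each case imposes two independent real conditions on the harmonic function $u$, hence on its boundary values.
So $h$ is an immersion of codimension at least two.
\end{proof}

\begin{prop}\label{prop_connected}
Let $C$ and $C'$ be central curves joined by a path of central curves.
There is a connected set $\mc P$ of exact nodal curves with expanding primitives, open in the set of exact curves, which contains all exact nodal curves sufficiently close to $C$ or $C'$.
\end{prop}

\begin{proof}
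Fredholm maps are locally proper~\cite{smale}.
So the path has a closed neighborhood $\mc N\subset\mc D$ on which $\kappa$ is proper.
By Lemma~\ref{lem_closed} we may assume that all exact curves in $\mc N$ have expanding primitives, with links isotopic to $\Lambda_C$.
Let $\mc E\subset\mc N$ be the closed set of limits of smooth exact curves.
By Lemma~\ref{lem_local} it contains all exact nodal curves of $\mc N$.
The map $h:\mc E\to\mc B$ is proper, and it is injective by Lemma~\ref{lem_unique}.
It is therefore a homeomorphism onto a closed set.

By the same lemma, the closed set $h(\mc E\cap\partial\mc N)$ does not meet the image of the path.
Choose a connected open neighborhood $\mc U$ of that image which is disjoint from it.
Let $\mc Z$ be the image of the curves in $\mc E$ which are not nodal.
It is closed.
By Lemma~\ref{lem_codim} and Smale's transversality theorem~\cite{smale}, a generic path in $\mc U$ with endpoints outside $\mc Z$ avoids $\mc Z$.
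So $\mc U\setminus\mc Z$ is connected.

The intersection of $h(\mc E)$ with $\mc U\setminus\mc Z$ is closed in $\mc U\setminus\mc Z$, and it is open by Lemma~\ref{lem_local}.
It is thus empty or everything.
In either case its preimage $\mc P\subset\mc E$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_forward}]
By Lemma~\ref{lem_link} and Proposition~\ref{prop_connected}, the curves $C_t$ and $C'_t$ lie in one connected set $\mc P$ when $t$ is small.
Call a filling $L$ \textit{good} if $T(L)$ is a chart whose type is mutation equivalent to $Q(D)$.
This property is invariant under isotopy.
By part 2) of Theorem~\ref{thm_fillings} and part 1) of Lemma~\ref{lem_rigid}, it is preserved by changing the sign at a node of a smoothing.
So for a curve in $\mc P$ either all smoothings are good or none is.

By Lemma~\ref{lem_smoothing} the same alternative holds for all smooth exact curves near that curve.
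These are dense in $\mc P$, so the alternative is locally constant, hence constant on $\mc P$.
Since $L(D)$ is good, so is $L(D')$.
But $T(L(D'))$ is also a chart of type $Q(D')$, and part 2) of Lemma~\ref{lem_rigid} completes the proof.
\end{proof}

\section{Recovering the singularity}
\label{sec_recover}

By Lemma~\ref{lem_stack} and Theorem~\ref{thm_chart}, the mutation class of $Q(D)$ determines the stack $\mathfrak M_C:=[X_C/H]$.
The remaining half of Theorem~\ref{thm_main} thus follows from the next statement.

\begin{theorem}\label{thm_backward}
If $\mathfrak M_C\cong\mathfrak M_{C'}$, then $C$ and $C'$ have the same topological type.
\end{theorem}

Subsection~\ref{subsec_sums} describes the stratification of the stack by automorphism groups.
In Subsection~\ref{subsec_branch} we treat one branch by a computation in the skein of the annulus.
Subsection~\ref{subsec_several} reduces the general case to this one.

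\subsection{Direct sums}
\label{subsec_sums}

For a nonempty $S\subset\{1,\ldots,r\}$ let $C_S$ be the union of the corresponding branches, with variety $X_S$ and Milnor number
\begin{equation}\label{eq_milnor}
\mu_S=\sum_{i\in S}\mu_i+2\sum_{i<j\in S}I_{ij}-|S|+1 .
\end{equation}
If $C_S$ is smooth, then $X_S$ is a point.
Otherwise Theorem~\ref{thm_chart} applies to $X_S$, by Lemma~\ref{lem_link} and the existence of morsifications.

The lattice $K$ of Subsection~\ref{subsec_stack} is the kernel of the intersection form on $H_1(L)$.
It is generated by the boundary components $\chi_1,\ldots,\chi_r$, with the single relation $\sum\chi_i=0$.
So the units on $\mathfrak M_C$ are generated by constants and the monodromies $c_i$ of $\mathrm{gr}$, and the only relation is that $\prod c_i$ is constant.
Put $\chi_S:=\sum_{i\in S}\chi_i$.

Framed objects have no automorphisms, by Lemma~\ref{lem_link}.
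Hence the endomorphism algebra of an object embeds, through its action on $\mathrm{gr}$, in $\CC^r$.
It is then the algebra of functions constant on the blocks of a partition $\pi$ of the branches.
Its idempotents split the object into indecomposable objects on the links $\Lambda_{C_S}$, $S\in\pi$.
Conversely, every such direct sum has this endomorphism algebra.

Let $Z_\pi\subset\mathfrak M_C$ be the locus of these sums.
On it $\prod_{i\in S}c_i$ is constant for each $S\in\pi$.
So for general $c$ all objects are indecomposable, $H$ acts freely on the fiber, and the general leaf is defined.
The same holds for each $C_S$, with general leaves $Y_{S,c}$ of dimension $\mu_S-|S|+1$.
For a single branch there is just one leaf, $Y_i=X_i/H$.

The indecomposable objects form a dense open subset of the irreducible variety $X_S$, so we conclude:
\begin{enumerate}[1)]
\item The $Z_\pi$ with $k$ blocks are the irreducible components of the locus with stabilizer of dimension $k-1$, and $\dim Z_\pi=\sum_{S\in\pi}\mu_S-k+1$.
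\item The units which are constant on $Z_\pi$ form the sublattice of $K$ spanned by the $\chi_S$, $S\in\pi$.
\item A general fiber of $Z_\pi\to\Hom(K,\CC^\times)$, over its image, has coarse space $\prod_{S\in\pi}Y_{S,c}$.
\end{enumerate}

\subsection{One branch}
\label{subsec_branch}

Let $C$ be irreducible, with characteristic exponents $\beta_1/m<\cdots<\beta_g/m$, where $\beta_1>m$.
Put $m_0=m$, $m_j=\gcd(m_{j-1},\beta_j)$, and $n_j=m_{j-1}/m_j\geq2$, so that $m_g=1$.
Define
\[
E(q):=\frac{|X_C(\FF_q)|}{(q-1)^{m-1}},\qquad Z(u):=\frac{u^\mu E(u^{-1})}{1-u}.
\]

\begin{theorem}\label{thm_branch}
$E$ is a polynomial of degree $\mu$ which determines $m,\beta_1,\ldots,\beta_g$.
Consequently the variety $X_C/H$ determines the topological type of $C$.
\end{theorem}

For a partition $\lambda$ of $k$ write
\[
n(\lambda)=\sum_i(i-1)\lambda_i,\qquad d(\lambda)=n(\lambda)+\tfrac12\Big(k^2-\sum_i\lambda_i^2\Big).
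\]
Both vanish for $\lambda=(k)$ and strictly increase as $\lambda$ goes down in the dominance order $\trianglelefteq$.
Define integers $a_n(\lambda,\nu)$ in terms of Schur functions by
\[
s_\nu(z_1^n,z_2^n,\ldots)=\sum_\lambda a_n(\lambda,\nu)\,s_\lambda .
\]
Comparing the highest monomials shows that
\begin{equation}\label{eq_adams}
a_n(\lambda,\nu)\neq0\implies\lambda\trianglelefteq n\nu,\qquad
a_n(n\nu,\nu)=1,\qquad a_n\big((nk-1,1),(k)\big)=-1\quad(n\geq2).
\end{equation}

\begin{lemma}\label{lem_count}
With $\beta_0:=0$,
\begin{equation}\label{eq_count}
Z(u)=\sum_{\lambda^1,\ldots,\lambda^{g+1}}\frac{u^{n(\lambda^1)}}{\prod_{k}(1-u^k)}\;
\prod_{j=1}^g a_{n_j}(\lambda^j,\lambda^{j+1})\,u^{(\beta_j-\beta_{j-1})d(\lambda^j)/m_{j-1}} ,
\end{equation}
where $\lambda^j$ runs over the partitions of $m_{j-1}$ and $k$ over the hook lengths of $\lambda^1$.
\end{lemma}

\begin{proof}
For $M\in\GL_m(\FF_q)$, count the chains of flags of type $B$ whose two ends are related by $M$.
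As a function of $M$ this is, up to normalization, the element of the Hall algebra of the annulus assigned to $\Lambda_C$ in~\cite{haiden}.
We need its value at $M=1$.
Let $T_i$ be the operator on functions of flags which sums over all flags in the relative position of the $i$-th crossing.
These satisfy the braid relations and the skein relation $T_i^2=(q-1)T_i+q$, and
\[
\frac{E(q)}{q-1}=\frac{\operatorname{tr}T_B}{|\GL_m(\FF_q)|}.
\]

Put $u=q^{-1}$, and let $\psi_\lambda$ be the irreducible characters of the Hecke algebra, with a crossing acting as $uT_i$.
The class of a braid $b$ in the skein of the annulus is $[b]=\sum\psi_\lambda(b)s_\lambda$.
The multiplicity of $\psi_\lambda$ in the functions of flags is the degree of a unipotent character.
By the hook formula, this degree divided by $|\GL_m(\FF_q)|$ is
\[
\frac{u^{m^2+n(\lambda)-d(\lambda)}}{\prod_k(1-u^k)} .
\]
The length of $B$ is $m(m-1)+\dim X_C=m^2+\mu-1$.
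Therefore
\begin{equation}\label{eq_trace}
Z(u)=\sum_\lambda\frac{u^{n(\lambda)-d(\lambda)}}{\prod_k(1-u^k)}\,\psi_\lambda(B).
\end{equation}

We compute $[B]$ with the cabling formula of Rosso--Jones~\cite{rosso_jones}.
Let $n,l$ be coprime.
In the torus braid $(\sigma_1\cdots\sigma_{n-1})^l$ replace each strand by a bundle of parallel strands, and insert a braid $b$ into one bundle.
The formula says that the class of the result is the image of $[b]$ under
\[
s_\nu\longmapsto\sum_\lambda a_n(\lambda,\nu)\,u^{\,l(d(\lambda)/n-d(\nu))}s_\lambda .
\]
The series $F_j$ have characteristic exponents $1+\beta_j/m$.
So $B$ is conjugate to the braid obtained from a single strand by applying this operation with $(n,l)=(n_j,(m+\beta_j)/m_j)$ for $j=g,\ldots,1$.
The total exponent of $u$ is
\[
d(\lambda^1)+\sum_j(\beta_j-\beta_{j-1})\,d(\lambda^j)/m_{j-1}.
\]
Substituting in \eqref{eq_trace} gives the claim.
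\end{proof}

\begin{example}
For $y^2=x^3$ the lemma gives $Z=(1-u^4)/((1-u)(1-u^2))$, so $E=q^2+1$.
For $x=s^4$, $y=s^6+s^7$ it gives
\[
Z\prod_{k=1}^4(1-u^k)=1-u^7-u^8-u^9+u^{11}-u^{12}+u^{13}-u^{14}+u^{16}+u^{17}+u^{18}-u^{25}.
\]
In the proof below, $\beta_1$ is read from the term $-u^7$ and $\beta_2$ from the term $-u^{12}$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm_branch}]
$E$ is a rational function which is an integer at all prime powers, since $H$ acts freely.
So it is a polynomial.
By \eqref{eq_count} we have $Z(0)=1$, so $E$ has degree $\mu$ and determines $Z$.

For $1\leq k\leq g$ let $Z_k$ be the sum of the terms of \eqref{eq_count} in which $\lambda^k$ has one row.
By \eqref{eq_adams}, all later $\lambda^j$ in a nonzero term of $Z_k$ have one row.
Thus $Z_k$ depends only on $m,\beta_1,\ldots,\beta_{k-1}$.

In any other nonzero term $\lambda^k\trianglelefteq\nu:=(m_{k-1}-1,1)$, and then
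\[
\lambda^j\trianglelefteq(m_{j-1}/m_{k-1})\,\nu\qquad\text{for }j\leq k .
\]
All the numbers $\beta_j-\beta_{j-1}$ are positive.
So there is a unique term of lowest order in $u$: the one with equality for all $j\leq k$, and with $\lambda^j$ a single row for $j>k$.
Its coefficient is $-1$ by \eqref{eq_adams}.
Since $d(\nu)=m_{k-1}$, we get
\begin{equation}\label{eq_order}
\operatorname{ord}_u(Z-Z_k)=\beta_k+A_k,
\end{equation}
where $A_k$ depends only on $m,\beta_1,\ldots,\beta_{k-1}$, and $A_1=1$.

For $k=1$ this gives
\[
Z\equiv\prod_{i=1}^m(1-u^i)^{-1}\mod u^{m+2},
\]
which also holds for a smooth branch.
No series satisfies this congruence for two different values of $m$, so $Z$ determines $m$.
Then \eqref{eq_order} determines $\beta_1,\beta_2,\ldots$ in turn, until $m_k=1$.

Finally, by a theorem of Katz~\cite{katz}, a polynomial point count equals the Hodge--Deligne polynomial of the complex variety.
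Since $X_C\to X_C/H$ is a Zariski locally trivial torus bundle, $E$ is the Hodge--Deligne polynomial of $X_C/H$.
\end{proof}

\subsection{Several branches}
\label{subsec_several}

\begin{proof}[Proof of Theorem~\ref{thm_backward}]
We refer to the statements 1)--3) of Subsection~\ref{subsec_sums}.
An isomorphism of stacks identifies the lattices of units, so $r=r'$.
The case $r=1$ is Theorem~\ref{thm_branch}, so let $r\geq2$.

We first match the branches.
By 1) and 2) for partitions with two blocks, the isomorphism $K\cong K'$ identifies the sets of vectors $\chi_S$ and $\chi'_S$, where $S$ runs over the nonempty proper subsets.
The tensor $\sum_S\chi_S\otimes\chi_S$ is positive definite and invariant under permutations of the branches.
So it defines a multiple of the standard Euclidean structure on $\RR^r/\RR(1,\ldots,1)$, for which $|\chi_S|^2$ is proportional to $|S|(r-|S|)$.
The shortest $\chi_S$ are thus the $\pm\chi_i$.
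After renumbering we have $\chi_i\mapsto\pm\chi'_i$.
The sign is the same for all $i$, since $\sum\chi'_i=0$ is the only relation.
By 2), the isomorphism then takes $Z_\pi$ to $Z'_\pi$ for every partition $\pi$.

Let $\pi_0$ be the partition into singletons, and let $\pi_{ij}$ be obtained by merging $i$ and $j$.
By 1) and \eqref{eq_milnor},
\[
\dim Z_{\pi_{ij}}-\dim Z_{\pi_0}=2I_{ij}.
\]
Hence $I_{ij}=I'_{ij}$.

It remains to show that $Y_i\cong Y'_i$.
By 3) for $\pi_0$ and Lemma~\ref{lem_product}, the lists $Y_1,\ldots,Y_r$ and $Y'_1,\ldots,Y'_r$ agree up to order.
If $r=2$ we may renumber once more and are done.

Let $r\geq3$, and suppose $Y_i\not\cong Y'_i$.
Then $Y'_i\cong Y_k$ for some $k$ in the complement $S$ of $i$.
Lemma~\ref{lem_product} for the partition with blocks $\{i\}$ and $S$ also gives $Y'_i\cong Y_{S,c}$.
If $C_k$ were singular, we would have $I_{kj}\geq2$ for all $j\neq k$, and by \eqref{eq_milnor}
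\[
\dim Y_{S,c}=\sum_{j\in S}\mu_j+2\Big(\sum_{j<l\in S}I_{jl}-|S|+1\Big)>\mu_k=\dim Y_k .
\]
So $C_k$ is smooth and $Y'_i$ is a point.
By symmetry $Y_i$ is a point as well, a contradiction.

By Theorem~\ref{thm_branch}, the branches $C_i$ and $C'_i$ have the same characteristic exponents.
As their intersection numbers also agree, $C$ and $C'$ have the same topological type.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{acampo} N.~A'Campo, \textit{Le groupe de monodromie du d\'eploiement des singularit\'es isol\'ees de courbes planes I}, Math. Ann. 213 (1975).
\bibitem{agv} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, \textit{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.
\bibitem{bfz} A.~Berenstein, S.~Fomin, A.~Zelevinsky, \textit{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).
\bibitem{bertola} M.~Bertola, \textit{Boutroux curves with external field: equilibrium measures without a variational problem}, Anal. Math. Phys. 1 (2011).
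\bibitem{casals_skeleta} R.~Casals, \textit{Lagrangian skeleta and plane curve singularities}, J. Fixed Point Theory Appl. 24 (2022).
\bibitem{casals_monodromy} R.~Casals, \textit{Monodromy of plane curve singularities and quiver mutation}, arXiv:2608.12484.
\bibitem{casals_gao} R.~Casals, H.~Gao, \textit{A Lagrangian filling for every cluster seed}, Invent. Math. 237 (2024).
\bibitem{casals_weng} R.~Casals, D.~Weng, \textit{Microlocal theory of Legendrian links and cluster algebras}, Geom. Topol. 28 (2024).
\bibitem{casals_zaslow} R.~Casals, E.~Zaslow, \textit{Legendrian weaves: $N$-graph calculus, flag moduli and applications}, Geom. Topol. 26 (2022).
\bibitem{dbm} P.~Du Bois, F.~Michel, \textit{The integral Seifert form does not determine the topology of plane curve germs}, J. Algebraic Geom. 3 (1994).
\bibitem{fpst} S.~Fomin, P.~Pylyavskyy, E.~Shustin, D.~Thurston, \textit{Morsifications and mutations}, J. London Math. Soc. 105 (2022).
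\bibitem{galashin_lam} P.~Galashin, T.~Lam, \textit{Plabic links, quivers, and skein relations}, Algebr. Comb. 7 (2024).
\bibitem{gls} G.-M.~Greuel, C.~Lossen, E.~Shustin, \textit{Introduction to singularities and deformations}, Springer, 2007.
\bibitem{gromov_schoen} M.~Gromov, R.~Schoen, \textit{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem{guillermou} S.~Guillermou, \textit{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).
\bibitem{gks} S.~Guillermou, M.~Kashiwara, P.~Schapira, \textit{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem{gusein_zade} S.~M.~Gusein-Zade, \textit{Dynkin diagrams for singularities of functions of two variables}, Funct. Anal. Appl. 8 (1974).
\bibitem{haiden} F.~Haiden, \textit{Legendrian skein algebras and Hall algebras}, Math. Ann. 381 (2021), 631--684.
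\bibitem{henry_rutherford} M.~B.~Henry, D.~Rutherford, \textit{Ruling polynomials and augmentations over finite fields}, J. Topol. 8 (2015).
\bibitem{jin_treumann} X.~Jin, D.~Treumann, \textit{Brane structures in microlocal sheaf theory}, J. Topol. 17 (2024).
\bibitem{katz} N.~M.~Katz, appendix to T.~Hausel, F.~Rodriguez-Villegas, \textit{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).
\bibitem{knps} L.~Katzarkov, A.~Noll, P.~Pandit, C.~Simpson, \textit{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem{lam_speyer} T.~Lam, D.~Speyer, \textit{Cohomology of cluster varieties I: Locally acyclic case}, Algebra Number Theory 16 (2022).
\bibitem{rosso_jones} M.~Rosso, V.~Jones, \textit{On the invariants of torus knots derived from quantum groups}, J. Knot Theory Ramifications 2 (1993).
\bibitem{shen_weng} L.~Shen, D.~Weng, \textit{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma 9 (2021).
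\bibitem{stw} V.~Shende, D.~Treumann, H.~Williams, \textit{On the combinatorics of exact Lagrangian surfaces}, arXiv:1603.07449.
\bibitem{stwz} V.~Shende, D.~Treumann, H.~Williams, E.~Zaslow, \textit{Cluster varieties from Legendrian knots}, Duke Math. J. 168 (2019).
\bibitem{stz} V.~Shende, D.~Treumann, E.~Zaslow, \textit{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).
\bibitem{smale} S.~Smale, \textit{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).
\bibitem{tamarkin} D.~Tamarkin, \textit{Microlocal condition for non-displaceability}, in: Algebraic and analytic microlocal analysis, Springer, 2018.
\bibitem{vey} J.~Vey, \textit{Sur le lemme de Morse}, Invent. Math. 40 (1977).
\bibitem{wall} C.~T.~C.~Wall, \textit{Singular points of plane curves}, Cambridge University Press, 2004.
\end{thebibliography}

\end{document}
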